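\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bV}{\overline{V}}
\newcommand{\bM}{\overline{M}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\epf}{$\Box$\medskip}

\title[Endomorphisms of finite index subgroups]{On endomorphisms of finite
index subgroups of surface mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mapping class groups, surfaces, finite index subgroups,
superrigidity, moduli of curves}

\begin{document}
\maketitle

\begin{quote}
{\footnotesize ABSTRACT: Let $\Gamma$ be a finite index subgroup of the
mapping class group of a closed orientable surface of sufficiently large
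genus. We show that a homomorphism from $\Gamma$ to this mapping class group
is a conjugation unless its image is virtually abelian, and that every
homomorphism from $\Gamma$ to the mapping class group of a surface of smaller
complexity has virtually abelian image.}
\end{quote}

\section{Introduction}

Let $S$ be a closed connected oriented surface of genus $g$. We write $\M_S$
for its mapping class group, and $\M_S^*$ for the extended mapping class
group, in which orientation reversing classes are allowed. We use the same
notation for a surface $R$ of finite type, by which we mean a connected
oriented surface of genus $h$ with $n$ punctures and negative Euler
characteristic. The complexity of $R$ is $\xi(R)=3h-3+n$.

Recall that a group is virtually abelian if it has an abelian subgroup of
finite index. We call a homomorphism $\phi$ from a subgroup $\Gamma$ of $\M_S$
to $\M_S$ a conjugation if there is $f\in\M_S^*$ with
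$\phi(\gamma)=f\gamma f^{-1}$ for all $\gamma\in\Gamma$.

N.V. Ivanov and J.D. McCarthy \cite{im} proved that injective endomorphisms of
$\M_S$ are automorphisms, and M. Korkmaz \cite{k1} proved the same for
endomorphisms whose image has finite index. Homomorphisms defined on the whole
of $\M_S$ have since been classified for a large range of targets by W. Harvey
and Korkmaz \cite{hk}, F. Castel \cite{ca}, J. Aramayona and J. Souto
\cite{as}, and R. De Pool \cite{dp}. Their proofs use torsion elements or braid
and lantern relations, which are lost in a subgroup $\Gamma$ of finite index.
For such a subgroup, injective homomorphisms $\Gamma\to\M_S$ are known to be
conjugations when $g\geq3$, by work of Ivanov \cite{i2} and E. Irmak
\cite{ir1}; see also \cite{bm,sh}. The superrigidity theorem of Margulis, which
is the model for these results, does not assume injectivity. Questions about
homomorphisms of finite index subgroups are raised in the problem lists
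\cite{fa,i3,k3}.

In this paper we remove the hypothesis of injectivity in large genus. We prove
that there is a constant $g_0$ such that, if $g\geq g_0$ and $\Gamma$ is any
subgroup of finite index in $\M_S$, then every homomorphism $\Gamma\to\M_S$ is
a conjugation or has virtually abelian image. Every homomorphism
$\Gamma\to\M_R$ with $\xi(R)<\xi(S)$ has virtually abelian image
(Theorem \ref{main}). The principal step holds for all $R$: a homomorphism
$\Gamma\to\M_R$ which kills a power of each nonseparating Dehn twist has
virtually abelian image (Theorem \ref{killed}).

The proof relies on a theorem of G. Daskalopoulos and C. Mese, which turns a
homomorphism into a holomorphic map on a finite cover of moduli space. The
irreducibility of the monodromy of such maps is used as in the work of De Pool
and Souto \cite{ds}. Our treatment of Dehn twists follows M. Bridson \cite{br}
and A. Putman \cite{p1}. The new ingredient is in Section \ref{planar}. If the
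homomorphism kills powers of the twists, then the holomorphic map cannot depend
on the moduli of two disjoint subsurfaces. We show that this is impossible, by
combining the Hodge index theorem with a second moment computation on the
finite group $\M_S/\Gamma$.

Ivanov \cite{i3} conjectured that finite index subgroups of $\M_S$ have finite
abelianization. For a given $S$, this is equivalent to the assertion that the
virtually abelian images above are finite. We neither use nor prove it.

\section{Images of Dehn twists}

From now on $g\geq16$. A curve is the isotopy class of an essential
nonperipheral simple closed curve, and $t_a$ is the right Dehn twist about $a$.
A multicurve is a set of pairwise disjoint curves, and a multitwist is a
product of powers of the twists about the curves of a multicurve. Subsurfaces
are compact and connected, with essential boundary and negative Euler
characteristic.

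Let $\Lambda_R$ be the subgroup of $\M_R$ which fixes each puncture and acts
trivially on $H_1(R;\Z/3)$. A subgroup of $\M_R$ is nonelementary if it contains
two independent pseudo-Anosov elements. If a group $G$ preserves a component
$X$ of the complement of a multicurve, we regard $X$ as a surface of finite
type and write $G|X$ for the image of $G$ in $\M_X$.

\begin{thm}\label{sub}
{\rm (a)} If $G\leq\Lambda_R$ preserves a multicurve $C$, then it fixes each
curve of $C$, each side of each curve, and each component $X$ of $R-C$. The
groups $G|X$ are torsion free, and an element which is trivial on all $X$ is a
multitwist about $C$. If $C$ is a maximal invariant multicurve, then each $G|X$
is trivial, generated by a pseudo-Anosov element, or nonelementary.

{\rm (b)} The centralizer of a pseudo-Anosov element is virtually cyclic. A
nonelementary group has finite centralizer, and its infinite normal subgroups
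are nonelementary.

{\rm (c)} Solvable subgroups of $\M_R$ are virtually abelian.
\end{thm}

Parts (a) and (b) can be found in Ivanov's book \cite{i1}, and (c) is due to
J. Birman, A. Lubotzky and McCarthy \cite{blm}.

Let $\Gamma$ have finite index in $\M_S$ and let $\phi:\Gamma\to\M_R$ be a
homomorphism. Except in the statements of Theorems \ref{killed} and \ref{main}
and of the corollary, we assume that
\begin{equation}\label{standing}
\Gamma\ \hbox{is normal in }\M_S,\qquad \Gamma\leq\Lambda_S,\qquad
\phi(\Gamma)\leq\Lambda_R.
\end{equation}
This can always be arranged by passing to a subgroup of finite index. Let $N$ be
the index of $\Gamma$, so that $t_a^N\in\Gamma$ for all $a$.

For a subsurface $Y$ of $S$, let $\M_Y^\partial$ be the mapping class group of
$Y$ relative to its boundary. Let $\Gamma(Y)$ be the preimage of $\Gamma$ in
$\M_Y^\partial$, and let $G_Y$ be the image of $\Gamma(Y)$ under $\phi$. If $Y$
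has genus at least two, then $H_1(\M_Y^\partial;\Q)=0$ \cite{k2}. Since boundary
twists are central, the transfer then gives the following fact.

\medskip
\noindent$(*)$ {\it If $Y$ has genus at least two, every homomorphism from a
finite index subgroup of $\M_Y^\partial$ to $\Q$ vanishes on the powers of the
boundary twists.}

\begin{lemma}\label{twist}
For every curve $a$ on $S$, the element $\phi(t_a^N)$ is a multitwist.
\end{lemma}
\pf Choose $Y$ of genus at least two with $a$ as a boundary curve. If
$\phi(t_a^N)$ is not a multitwist, then it is pseudo-Anosov on some component
$X$ of the complement of its canonical reduction system. The group $G_Y$
centralizes it, so $G_Y|X$ is infinite cyclic. This contradicts $(*)$. \epf

We may therefore write
\[
\phi(t_a^N)=\prod_c t_c^{Nm(c,a)},\qquad m(c,a)\in\Q .
\]
Let $\tilde a$ be the multicurve of all $c$ with $m(c,a)\neq0$. We say that $a$
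is {\it killed} if $\tilde a$ is empty, and that $a$ {\it survives} otherwise.
If $\mu$ is a multicurve, then so is $\tilde\mu=\bigcup_{a\in\mu}\tilde a$,
because commuting multitwists have disjoint curves.

Let $c$ be a curve on $R$. Suppose that $Y_1,\ldots,Y_k$ are subsurfaces of $S$
with disjoint interiors, and that each $Y_j$ has a boundary curve $a_j$ with
$c\in\tilde a_j$. The group $G$ generated by the $G_{Y_j}$ centralizes
$\phi(t_{a_1}^N)$, and so it fixes $c$. Choose a maximal $G$-invariant
multicurve $C$ containing $c$, and let $X_1,X_2$ be the components of $R-C$ on
the two sides of $c$; they may coincide. We say that $Y_j$ {\it controls} $X_i$
if $G_{Y_j}|X_i$ is nonelementary.

\begin{lemma}\label{control}
{\rm (a)} If $Y_j$ controls $X_i$, then $G_{Y_l}|X_i$ is trivial for $l\neq j$.
In particular, at most two of the $Y_j$ control $X_1$ or $X_2$.

{\rm (b)} If $Y_j$ has genus at least two, then it controls $X_1$ or $X_2$.

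{\rm (c)} Suppose that $Y_j$ has genus one and at most two boundary curves, and
that the sum of $m(c,a)$ over these curves $a$ is not zero. If $Y_j$ controls
neither $X_1$ nor $X_2$, then $c\in\tilde y$ for some curve $y$ which is
nonseparating in $Y_j$.
\end{lemma}
\pf The groups $G_{Y_j}$ commute, so (a) follows from Theorem \ref{sub}.

Suppose that $Y=Y_j$ controls neither component. Since $G_Y$ is normal in $G$,
each $G_Y|X_i$ is trivial or generated by a pseudo-Anosov element. Let
$X=X_1\cup c\cup X_2$. Then $G_Y|X$ is an extension of an abelian group by a
subgroup of $\langle t_c\rangle$, so it is virtually abelian. For every curve
$y$ in $Y$ or in $\partial Y$, the multitwist $\phi(t_y^N)$ is trivial on $X_1$
and $X_2$, and hence restricts to $t_c^{Nm(c,y)}$ on $X$. It follows that there
is a homomorphism $\tau$ from a finite index subgroup of $\Gamma(Y)$ to $\Q$
with $\tau(t_y^l)=l\,m(c,y)$ whenever $t_y^l$ is in this subgroup. In genus at
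least two this contradicts $(*)$, which proves (b).

In the situation of (c), let $\bar\tau:\M_Y^\partial\to\Q$ be the transfer of
$\tau$. It is not zero on the product of the boundary twists. By the chain
relation, this product is also a product of twists about nonseparating curves
of $Y$. The value of $\bar\tau$ on such a twist is a linear combination of
numbers $m(c,y)$ with $y$ nonseparating in $Y$. Hence one of these numbers is
not zero. \epf

\section{Holomorphic maps of moduli spaces}

Let $T_R$ be the Teichm\"uller space of $R$, and let $\overline T_R$ be its
completion in the Weil--Petersson metric, which is a CAT(0) space. Let $\bM_R$
be the Deligne--Mumford compactification of the moduli space of $R$ with
labelled punctures. We put $V=T_S/\Gamma$, and let $\bV$ be the normalization of
$\bM_S$ in $V$. It is a projective variety, on which $Q=\M_S/\Gamma$ acts with
quotient $\bM_S$. Its strata correspond to the $\Gamma$-orbits of multicurves.

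Let $Y$ be a subsurface whose complement $Y'$ is also a subsurface. We regard
the boundary curves of $Y$ as labelled punctures, put $V_Y=T_Y/\Gamma(Y)$, and
let $\bV_Y$ be the normalization of $\bM_Y$ in $V_Y$. There is a finite map
$\bV_Y\times\bV_{Y'}\to\bV$ onto the closure of the stratum of $\partial Y$.

Given a morphism $p$ from $\bV$ to a projective variety, we call $Y$
{\it active} if $p$ is not constant on $\bV_Y\times\{z\}$. By the rigidity
lemma this does not depend on $z\in\bV_{Y'}$. It depends only on the
$\Gamma$-orbit of $Y$, and if $Y$ is active then so is every larger subsurface.

\begin{thm}\label{dm}
Let $W$ be a complete K\"ahler manifold of finite volume, and let
$\rho:\pi_1(W)\to\M_R$ have nonelementary image. If there is a
$\rho$-equivariant map $\widetilde W\to\overline T_R$ of finite energy, then
there is a $\rho$-equivariant pluriharmonic map $\widetilde W\to T_R$. If its
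real rank is at least three at some point, then it is holomorphic or
antiholomorphic.
\end{thm}

\begin{thm}\label{fam}
{\rm (a)} A $\phi$-equivariant holomorphic map $T_S\to T_R$ induces a morphism
$F:\bV\to\bM_R$, and in this case all $m(c,a)$ are nonnegative. Over the stratum
of $\mu$, the nodes of the stable curve given by $F$ are the curves of
$\tilde\mu$. Near this stratum, the smoothing parameter of the node $c$ is a
unit times $\prod_{a\in\mu}z_a^{m(c,a)}$, where $z_a$ is the smoothing parameter
of $a$ and the powers are taken on a finite cover.

{\rm (b)} Let $G\leq\M_R$ be torsion free. A holomorphic map from a smooth
connected quasiprojective variety to $T_R/G$ is either constant, with trivial
monodromy, or has nonelementary monodromy.

{\rm (c)} Each cotangent class $\psi_i$ has positive degree on every complete
curve in $\bM_R$ which is not contained in the boundary.
\end{thm}

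Theorem \ref{dm} is the main result of Daskalopoulos and Mese \cite{dm}. The
map takes values in a single stratum of $\overline T_R$, which must be $T_R$
because no multicurve is invariant. Theorem \ref{fam} collects standard facts on
families of curves. Part (a) is the extension theorem for holomorphic families
together with stable reduction \cite{ima,jo,acg}. For (c), see \cite{ke}. In
(b), the irreducibility of the monodromy is proved in \cite{shi,ds}. It cannot
be generated by a pseudo-Anosov element. Otherwise the family, restricted to a
suitable curve, would have trivial monodromy at the punctures and would extend
to a complete nonconstant family of smooth curves. The Weil--Petersson form
would have positive integral over it, although $H^2(\Z;\mathbf R)=0$.

\begin{prop}\label{model}
Suppose that $\phi(\Gamma)$ is nonelementary.

{\rm (a)} If some curve survives, then, for one of the two orientations of $R$,
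there is a $\phi$-equivariant holomorphic map $T_S\to T_R$.

{\rm (b)} In any case, there is a nonconstant morphism $p$ from $\bV$ to a
projective variety for which two disjoint subsurfaces with killed boundary
curves are never both active.
\end{prop}
\pf (a) Give $V$ McMullen's K\"ahler metric \cite{mc}, which is complete, has
finite volume, and is comparable to the Teichm\"uller metric. We first
construct an equivariant Lipschitz map $T_S\to\overline T_R$.

For a pants decomposition $P$, the stabilizer of $P$ in $\Gamma$ is virtually
generated by the $t_a^N$ with $a\in P$. By Lemma \ref{twist}, its image has a
bounded orbit in $\overline T_R$, and hence a fixed point $x_P$. Choose the
$x_P$ equivariantly. Let $L$ be the Bers constant, let $\ell_P$ be the maximum of
the lengths of the curves of $P$, and let $w_P$ be the function
$\log(2L/\ell_P)$ truncated to $[0,1]$. These functions are uniformly Lipschitz,
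their sum is at least $\log2$, and a bounded number of them are nonzero near any
point. Two pants decompositions whose weights are nonzero near the same point
have bounded intersection number. Such pairs form finitely many
$\Gamma$-orbits, so the corresponding points $x_P$ are at bounded distance.
Hence the barycenter of the $x_P$ with weights $w_P$ is a Lipschitz equivariant
map. It has finite energy, and Theorem \ref{dm} gives a pluriharmonic map $u$.

Let $a$ survive and let $c\in\tilde a$. Choose subsurfaces $Y_1,Y_2$ with
disjoint interiors on the two sides of $a$. We can take both of genus at least
two, unless $a$ bounds a one-holed torus, in which case we take this torus as
$Y_1$. If the torus controls neither side of $c$, then by Lemma \ref{control}(c)
we may replace $a$ by a nonseparating curve. So we may assume that $Y_i$
controls $X_i$ for $i=1,2$. Choose $f_i\in\Gamma(Y_i)$ whose image is
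pseudo-Anosov on $X_i$. Then $f_1$, $f_2$ and $t_a^N$ generate a group
$A\cong\Z^3$ on which $\phi$ is injective. The map $T_S/A\to T_R/\phi(A)$ induced
by $u$ is a homotopy equivalence, so it pulls back some $3$-form nontrivially.
Thus $u$ has rank at least three somewhere, and (a) follows.

(b) By Theorem \ref{sub}(b), it is enough to find a nonconstant $p$ such that
$G_Y$ is nonelementary whenever $Y$ is active and has killed boundary curves.
If there is an equivariant holomorphic map, take $p=F$. The curves given by $F$
are smooth over the stratum of $\partial Y$, and Theorem \ref{fam}(b) applies
to $V_Y$.

By (a), it remains to treat the case in which all curves are killed. The local
fundamental groups of $V$ at the points of $\bV$ are virtually generated by
powers of Dehn twists. As $\Lambda_R$ is torsion free, $\phi$ is trivial on
them. Hence $\phi$ factors through $\pi_1(W)$, where $W\to\bV$ is a projective
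resolution which is an isomorphism over $V$. Theorem \ref{dm} gives a
pluriharmonic map $u:W\to T_R/\Lambda_R$. If it has rank at least three
somewhere, we are in the case already treated.

Suppose that $u$ has rank at most two. We factor it through a curve, as in
\cite{ct}. The map $u$ is real analytic. If its rank were at most one
everywhere, its lift would map into a geodesic \cite{sa1}, and $\phi(\Gamma)$
would be elementary. So $u$ has rank two on a dense open set $O$, and $u(W-O)$
is a compact subanalytic set of dimension at most one. The curvature term
$\langle\mathrm{Rm}(A,B)\bar A,\bar B\rangle$ vanishes for
$A,B\in du(T^{1,0}W)$ \cite{sa2}. Since the Weil--Petersson metric has negative
sectional curvature, $du(T^{1,0}W)$ has dimension one on $O$. That is, the
kernel of $du$ is a complex hyperplane.

Near a component of a fiber over a point outside $u(W-O)$, the map $u$ is
therefore a proper submersion onto a disk, whose fibers are disjoint homologous
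connected complex hypersurfaces. By a theorem of B. Totaro
\cite[Theorem 2.1]{to}, any three such hypersurfaces lie in fibers of a morphism
$p:W\to B$ with connected fibers onto a smooth curve. The remaining
hypersurfaces of the family miss these fibers, so they also lie in fibers of
$p$. Thus $u$ is constant on an open set of fibers of $p$. By analyticity and
continuity, $u=v\circ p$ for a continuous map $v:B\to T_R/\Lambda_R$.

If $p$ is not constant on an irreducible variety mapping to $W$, then the
fundamental group of this variety has image of finite index in $\pi_1(B)$. Its
monodromy then has finite index in $\phi(\Gamma)$. The fibers of $W\to\bV$ have
trivial monodromy, so $p$ is constant on them and descends to the normal variety
$\bV$. The same observation, applied to $V_Y\to\bV\to B$, shows that $G_Y$ has
finite index in $\phi(\Gamma)$ when $Y$ is active. \epf

\section{Subsurfaces of genus zero}\label{planar}

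In this section $p$ is an arbitrary nonconstant morphism from $\bV$ to a
projective variety, and $D$ is the pullback of an ample class. Thus $D$ is nef,
and $p$ contracts exactly the curves on which $D$ has degree zero.

For $2\leq n\leq g$, let $\PP_n$ be the set of subsurfaces of genus zero with
$n+1$ boundary curves and connected complement. We call one boundary curve
the outer one, and call the other $n$ the holes. All curves in such a subsurface
are nonseparating in $S$. Every orientation preserving homeomorphism between two
members of $\PP_n$ extends to $S$.

For $Y\in\PP_n$, let $\alpha_Y$ be the function on $Q$ whose value at $q$ is $1$
if $qY$ is active and $0$ if not. Let $\E$ denote the average over $Q$, and give
the functions on $Q$ the inner product $\langle v,w\rangle=\E[vw]$. Since
$\alpha_{fY}(q)=\alpha_Y(qf)$, the average of any expression in these functions
is unchanged when all subsurfaces involved are moved by the same $f\in\M_S$. In
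particular,
\[
u_n=\E[\alpha_Y]\qquad\hbox{and}\qquad d_n=u_n-u_{n-1}\geq0
\]
depend only on $n$.

If a curve $x$ in $Y$ encloses $k$ holes, let $Y/x\in\PP_{n-k+1}$ be the part of
$Y$ outside $x$; the curve $x$ is a hole of $Y/x$. We put
\[
v_x=v_x^Y=\alpha_Y-\alpha_{Y/x}.
\]
This function takes the values $0$ and $1$, and $\E[v_x]=u_n-u_{n-k+1}$. We call
two curves in $Y$ {\it separate} if they are disjoint and enclose disjoint sets
of holes.

\begin{lemma}\label{hodge}
Let $Y\in\PP_n$ with $n\geq4$, and let $x$ and $y$ be separate curves, each
enclosing two holes. Then
\[
\langle v_x,v_y\rangle\leq\frac{2}{n-2}\,d_n .
\]
\end{lemma}
\pf Suppose first that $Y$ is active. Consider the Galois covering
$\pi:\bV_Y\to\bM_{0,n+1}$, where the outer curve has label $0$. For holes
$i\neq j$, let $\delta_{ij}$ be the divisor on which they collide. The
components of its preimage correspond to the $\Gamma(Y)$-orbits of curves $x$
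enclosing $i$ and $j$. They are pairwise disjoint and $\Q$-Cartier, since $\pi$
is branched only along a normal crossing divisor. Such a component is
contracted to a point by $p$ exactly when $Y/x$ is not active.

Let $E_{ij}$ be the part of $\pi^*\delta_{ij}$ supported on the contracted
components, and let $E=\sum E_{ij}$. Let $a_{ij}$ be the proportion of
$f\in\M_Y^\partial/\Gamma(Y)$ for which $Y/f(x)$ is not active. If $x$ and $y$
are separate curves enclosing $i,j$ and $k,l$, let $b_{ij,kl}$ be the proportion
for which neither $Y/f(x)$ nor $Y/f(y)$ is active.

The class $\psi_0$ defines a birational morphism from $\bM_{0,n+1}$ to a
projective space \cite{kap}. We have
\[
\delta_{ij}^2\,\psi_0^{n-4}=-\int_{\bM_{0,n}}\psi_1\psi_0^{n-4}=-(n-3),
\qquad
\delta_{ij}\,\delta_{kl}\,\psi_0^{n-4}=\int_{\bM_{0,n-1}}\psi_0^{n-4}=1
\]
for distinct $i,j,k,l$, while $\delta_{ij}$ and $\delta_{ik}$ are disjoint.
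Let $\Sigma\subset\bV_Y$ be the preimage of a general plane. It is an
irreducible surface by Bertini's theorem. The Galois group permutes transitively
the components over $\delta_{ij}$, and also the points over any point of
$\delta_{ij}\cap\delta_{kl}$. Therefore, on $\Sigma$,
\[
\frac{E^2}{\deg\pi}=-(n-3)\sum a_{ij}+\sum b_{ij,kl},
\]
where the first sum has $\binom n2$ terms and the second has
$\binom n2\binom{n-2}2$ terms.

A general plane passes through two general points, so $p$ is not constant on
$\Sigma$. Thus $D$ is nef and not numerically trivial on $\Sigma$, and
$D\cdot E=0$. By the Hodge index theorem, $E^2\leq0$.

Now apply this to $qY$, put $a_{ij}=b_{ij,kl}=0$ when $qY$ is not active, and
average over $q\in Q$. The average of each $a_{ij}$ is $d_n$, and the average of
each $b_{ij,kl}$ is $\langle v_x,v_y\rangle$. Hence
$\binom{n-2}2\langle v_x,v_y\rangle\leq(n-3)d_n$. \epf

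\begin{lemma}\label{decay}
There are absolute constants $\eta>0$ and $n_1\geq10$ such that
$d_{n-3}\geq(1+\eta)d_n$ whenever $n_1\leq n\leq g$.
\end{lemma}
\pf For separate curves $x,y$ in $Y\in\PP_k$, put
\[
w(Y;x,y)=v_x^Y-v_x^{Y/y}=\alpha_Y-\alpha_{Y/x}-\alpha_{Y/y}+\alpha_{Y/x/y}.
\]
This function takes values in $\{-1,0,1\}$, and it equals $1$ exactly where
$v_xv_y=1$. If $x$ and $y$ enclose two holes each, its average is
$d_k-d_{k-1}$. In this case Lemma \ref{hodge} gives
\begin{equation}\label{second}
d_{k-1}\geq\Big(1-\frac2{k-2}\Big)d_k,\qquad
\E|w(Y;x,y)|\leq\frac{4}{k-2}\,d_k+d_{k-1}-d_k .
\end{equation}

We may assume that $d=d_n>0$. We shall show that, if $\epsilon$ is a
sufficiently small absolute constant and $n\geq1/\epsilon$, then
$d_{k-1}>(1+\epsilon)d_k$ for some $k\in\{n,n-1,n-2\}$. Together with the first
inequality in (\ref{second}), this proves the lemma with $\eta=\epsilon/2$ and
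$n_1$ large.

Suppose not. Write $A\approx B$ if $|A-B|$ is at most an absolute constant
times $\epsilon d$. By (\ref{second}), $d_k\approx d$ for $n-3\leq k\leq n$. Fix
$Y\in\PP_n$. If $x$ encloses three holes and $x'$ is a curve inside $x$
enclosing two of them, then
\[
w(Y;x,y)=w(Y;x',y)+w(Y/x';x,y).
\]
Also, $w$ is symmetric in $x$ and $y$. So (\ref{second}) gives
\begin{equation}\label{stable}
\E|v_x^Y-v_x^{Y/y}|\approx0\qquad\hbox{and}\qquad\langle v_x,v_y\rangle\approx0
\end{equation}
for all separate curves $x,y$ enclosing at most three holes each.

An arc $e$ joining two holes determines a curve enclosing them, which we also
call $e$. Likewise, a triangle $T$ with vertices at three holes, and with no
hole in its interior, determines a curve enclosing its vertices. In a member of
$\PP_k$, any two pairs of disjoint arcs with exactly one hole in common are
equivalent under a homeomorphism. Let $s_k$ be the value of
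$\langle v_e,v_{e'}\rangle$ on such a pair, and let $s=s_n$. Applying
(\ref{stable}) with $y$ separate from $e$ and $e'$, we get $s_{n-1}\approx s$.

If $f$ is a side of $T$, then $v_T=v_f+v_T^{Y/f}$, and the two summands have
disjoint supports. In $Y/f$, the curve $T$ is given by an arc. We deduce the
following values.
\begin{enumerate}
\item[(i)] $\|v_e\|^2=d$ and $\|v_T\|^2\approx2d$. If $f$ is a side of $T$, then
$\langle v_T,v_f\rangle=d$.
\item[(ii)] If $e$ meets $T$ only in one vertex, then
$\langle v_T,v_e\rangle\approx s$. Indeed, let $f$ be the opposite side of $T$.
By (\ref{stable}),
$\langle v_T,v_e\rangle\approx\langle v_T^{Y/f},v_e^{Y/f}\rangle=s_{n-1}$.
\item[(iii)] If $T$ and $T'$ meet exactly in a side $f$, then
$\langle v_T,v_{T'}\rangle=d+s_{n-1}\approx d+s$.
\end{enumerate}

For a triangle $T$ with sides $e_1,e_2,e_3$, put
\[
z_T=v_T-\tfrac12(v_{e_1}+v_{e_2}+v_{e_3}).
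\]
Then
\[
\|z_T\|^2\approx2d-3d+\tfrac14(3d+6s)=\tfrac14(6s-d).
\]
Let $T=123$ and $T'=234$ be triangles meeting exactly in the side $23$. Of the
nine pairs formed by a side of $T$ and a side of $T'$, one is $(23,23)$, two are
the separate pairs $(12,34)$ and $(13,24)$, and six have exactly one hole in
common. Hence
\[
\langle z_T,z_{T'}\rangle\approx(d+s)-(d+2s)+\tfrac14(d+6s)=\tfrac14(d+2s).
\]
It follows that
\[
\|z_T-z_{T'}\|^2\approx2s-d .
\]
On the other hand,
\[
\|v_{12}+v_{34}-v_{13}-v_{24}\|^2\approx4d-8s .
\]
Both left sides are nonnegative, so $s\approx d/2$. Therefore
$\|z_T\|^2\approx d/2$ and $\|z_T-z_{T'}\|^2\approx0$.

Now take an embedded strip of four triangles $T_1=123$, $T_2=234$, $T_3=345$,
$T_4=456$. By the triangle inequality, $\|z_{T_1}-z_{T_4}\|^2\approx0$. But
$T_1$ and $T_4$ are separate, so $\langle z_{T_1},z_{T_4}\rangle\approx0$ by
(\ref{stable}), and $\|z_{T_1}-z_{T_4}\|^2\approx d$. For small $\epsilon$ this
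is a contradiction. \epf

Fix an integer $k_0>1+1/\eta$, and let $g_0=k_0n_1$. Note that $g_0\geq16$.

\begin{prop}\label{two}
If $g\geq g_0$, then there are two disjoint active subsurfaces of $S$ all of
whose boundary curves are nonseparating.
\end{prop}
\pf Suppose not. A member of $\PP_g$ contains $k_0$ pairwise disjoint members of
$\PP_{n_1}$. In any translate of this configuration at most one of them is
active, so $u_g\geq k_0u_{n_1}$. By Lemma \ref{decay},
\[
u_g=u_{n_1}+\sum_{n=n_1+1}^g d_n
\leq u_{n_1}+\frac1\eta\,(d_{n_1}+d_{n_1-1}+d_{n_1-2})
\leq\Big(1+\frac1\eta\Big)u_{n_1}.
\]
Hence $u_{n_1}=0$, and so $u_3=0$.

The class $\sum_{q\in Q}q^*D$ is the pullback of a nonzero nef rational class on
$\bM_S$, which we may write as $a\lambda-\sum_{i\geq0}b_i\delta_i$ \cite{acg}.
Its degree on the curve $\bM_{0,4}$ given by a member of $\PP_3$ is $b_0$. Thus
$u_3=0$ implies $b_0=0$. A nef class satisfies $0\leq b_i\leq2b_0$ for $i\geq1$
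\cite[Theorem 2.1]{gkm}. So our class is $a\lambda$ with $a>0$. As each $q^*D$
is nef, $p$ contracts every curve on which $\lambda$ has degree zero. As
$\lambda$ is positive on a family of elliptic tails, some one-holed torus in $S$
is active.

Let $Y$ be a two-holed torus with connected complement. The class $\lambda$ has
degree zero on the fibers of $\bV_Y\to\bM_{1,2}\to\bM_{1,1}$. Hence the
restriction of $p$ to $\bV_Y$ factors through the curve $B$ in the Stein
factorization of this map. For each one-holed torus $H\subset Y$, the curve in
$\bV_Y$ corresponding to $H$ maps onto $B$. Thus $H$ is active if and only if
$Y$ is.

We finish with the method of \cite{p2}. Let $a_1,a_2,a_3$ be the first three
curves in the chain of the Humphries generating set \cite{fm}. Let $H$ and $Y$
be regular neighborhoods of $a_1\cup a_2$ and of $a_1\cup a_2\cup a_3$. Each
Humphries generator $t$ either preserves $H$ or is supported in $Y$. So, for
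$f\in\M_S$, if $fH$ is active then so is $ft^{\pm1}H$. Therefore all one-holed
tori are active, and so are all translates of $Y$. The boundary curves of $Y$
are nonseparating, and $Y$ has two disjoint translates. This is a contradiction.
\epf

\begin{thm}\label{killed}
Let $S$ be a closed surface of genus at least $g_0$, let $\Gamma$ be a subgroup
of finite index in $\M_S$, and let $R$ be any surface of finite type. If the
kernel of a homomorphism $\phi:\Gamma\to\M_R$ contains a nontrivial power of
$t_a$ for every nonseparating curve $a$, then $\phi(\Gamma)$ is virtually
abelian.
\end{thm}
\pf We may assume (\ref{standing}). By Propositions \ref{model}(b) and
\ref{two}, the group $\phi(\Gamma)$ is not nonelementary. Choose a maximal
$\phi(\Gamma)$-invariant multicurve. The same conclusion applies to the
restriction of $\phi$ to each component of its complement, after passing to a
subgroup of finite index. By Theorem \ref{sub}(a), all these restrictions have
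cyclic image. Hence $\phi(\Gamma)$ is solvable, and it is virtually abelian by
Theorem \ref{sub}(c). \epf

\section{Endomorphisms of finite index subgroups}

In the next three lemmas we assume that $\phi(\Gamma)$ is nonelementary and that
some nonseparating curve survives. We orient $R$ so that Proposition
\ref{model}(a) gives a holomorphic map. Thus we have the morphism $F$ of Theorem
\ref{fam}, and all $m(c,a)$ are nonnegative.

\begin{lemma}\label{label}
Let $a$ and $x$ be distinct disjoint curves, with $a$ nonseparating. If $x$ is
separating, suppose that the component of $S-(a\cup x)$ adjacent to $a$ has
genus at least six. Then $\tilde a$ and $\tilde x$ have no curve in common.
\end{lemma}
\pf Let $c\in\tilde a\cap\tilde x$. Suppose first that $a$ and $x$ are not
homologous for any choice of orientations. Then $S-(a\cup x)$ has a component of
genus at least six with at least three boundary components. It contains three
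disjoint subsurfaces of genus two, each having $a$ or $x$ as a boundary curve.
This contradicts parts (a) and (b) of Lemma \ref{control}.

Suppose now that $a$ and $x$ together cut $S$ into two subsurfaces $U$ and $U'$,
where $U$ has genus at least four. Choose disjoint subsurfaces $Y_1,Y_2\subset U$
of genus two, adjacent to $a$ and to $x$ respectively, and let $Y_3=U'$. By
Lemma \ref{control}, the subsurfaces $Y_1$ and $Y_2$ control the two sides of
$c$, so $Y_3$ controls neither. Hence $U'$ has genus one. Since
$m(c,a)+m(c,x)>0$, we have $c\in\tilde y$ for a curve $y$ which is nonseparating
in $U'$. But $S-(a\cup y)$ is connected, so this contradicts the first case.
\epf

By a {\it triple} we mean a multicurve $\mu=\{a,b,d\}$ which cuts $S$ into two
subsurfaces $Y$ and $Z$, each having all three curves as its boundary. Their
genera satisfy $g_Y+g_Z=g-2$, and we have $\xi(Y)=3g_Y$ and $\xi(Z)=3g_Z$.

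\begin{lemma}\label{size}
Let $\mu$ be a triple with $g_Y,g_Z\geq6$, let $a\in\mu$, and let
$c\in\tilde a$. The components of $R-\tilde\mu$ on the two sides of $c$ are
distinct, and they can be named $X_Y$ and $X_Z$ so that
\[
\xi(X_Y)\geq3g_Y\qquad\hbox{and}\qquad\xi(X_Z)\geq3g_Z .
\]
\end{lemma}
\pf By Theorem \ref{fam}(a), each component $X$ of $R-\tilde\mu$ gives a family
of smooth pointed curves over $V_Y\times V_Z$. The monodromy groups $G_Y|X$ and
$G_Z|X$ commute. By Theorems \ref{fam}(b) and \ref{sub}(b), the moduli of $X$
depend on at most one of the two factors.

Fix $z\in V_Z$, and let $B$ be a complete irreducible curve in
$\bV_Y\times\{z\}$ which meets $V_Y\times\{z\}$. The curves pinched at points of
$B$ belong to $\mu$ or lie in $Y$. If such a curve $x$ is separating, then $Z$
lies in the component of $S-(a\cup x)$ adjacent to $a$. So, by Lemma
\ref{label}, $m(c,x)=0$ for all these curves $x\neq a$. Near every point of $B$,
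the smoothing parameter of $c$ is therefore a unit times $z_a^{m(c,a)}$.

The conormal class of the divisor of a node is the sum of the two cotangent
classes at the node. We obtain
\[
\deg_B\,(\psi_{c^+}+\psi_{c^-})=m(c,a)\,\deg_B\,(\psi_{a^+}+\psi_{a^-}).
\]
On the right, the class on the side of $Z$ has degree zero, and the class on the
side of $Y$ has positive degree by Theorem \ref{fam}(c). Hence one of the
components adjacent to $c$ varies along $B$.

The same holds with $Y$ and $Z$ interchanged. So there are two distinct
components adjacent to $c$, of which $X_Y$ depends only on $V_Y$ and $X_Z$ only
on $V_Z$. Moreover, $X_Y$ varies along every curve $B$ as above. The map from
$V_Y$ to the moduli space of $X_Y$ thus has finite fibers, and
$\xi(X_Y)\geq\dim V_Y=3g_Y$. The other inequality is proved in the same way.
\epf

\begin{lemma}\label{single}
If $\xi(R)\leq3g-3$, then $\xi(R)=3g-3$, and $\tilde a$ is a single
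nonseparating curve for every nonseparating curve $a$.
\end{lemma}
\pf Let $a$ be a nonseparating curve which survives, and let $c\in\tilde a$. Let
$b$ be a curve disjoint from $a$ such that $S-(a\cup b)$ is connected. Complete
these to a triple $\mu=\{a,b,d\}$ with $g_Y,g_Z\geq7$. We have
\begin{equation}\label{count}
|\tilde\mu|+\sum_X\xi(X)=\xi(R)\leq3g-3,
\end{equation}
where $X$ runs over the components of $R-\tilde\mu$. By Lemma \ref{size}, both
$X_Y$ and $X_Z$ have complexity at least $21$. Since $|\tilde\mu|\geq1$, both
have complexity at most $3g-25$.

Suppose that $d$ is killed. Choose another triple $\mu'=\{a,b,d'\}$, whose sides
$Y'$ and $Z'$ have genera $g-8$ and $6$. Then $\tilde\mu\subset\tilde\mu'$. The
component $X_{Y'}$ is adjacent to $c$, so it is contained in $X_Y$ or in $X_Z$.
This is impossible, because $\xi(X_{Y'})\geq3g-24$. Hence $d$ survives.
Interchanging $b$ and $d$, we see that $b$ survives.

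By Lemma \ref{label}, $|\tilde\mu|\geq3$, while $\xi(X_Y)+\xi(X_Z)\geq3g-6$. So
(\ref{count}) shows that $\xi(R)=3g-3$, that $\tilde a$, $\tilde b$ and
$\tilde d$ are single curves, and that $X_Y$ and $X_Z$ are the only components
of positive complexity. By Lemma \ref{size} applied to $b$, the curve $\tilde b$
is also adjacent to both $X_Y$ and $X_Z$. Hence $c$ is nonseparating.

Any two nonseparating curves are joined by a sequence of nonseparating curves in
which consecutive ones are disjoint and have connected complement \cite{fm}. So
all nonseparating curves survive, and the argument applies to each of them.
\epf

The last result we need is due to Irmak \cite{ir2}.

\begin{thm}\label{irmak}
Let $S$ be closed of genus at least three. Every map from the set of
nonseparating curves of $S$ to itself which takes pairs of distinct disjoint
curves to pairs of distinct disjoint curves is induced by an element of
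$\M_S^*$.
\end{thm}

We can now prove our main theorem.

\begin{thm}\label{main}
Let $S$ be a closed orientable surface of genus $g\geq g_0$, and let $\Gamma$ be
a subgroup of finite index in $\M_S$.

{\rm (a)} If $R$ is a surface of finite type with $\xi(R)<3g-3$, then every
homomorphism $\Gamma\to\M_R$ has virtually abelian image.

{\rm (b)} Every homomorphism $\Gamma\to\M_S$ is a conjugation or has virtually
abelian image.
\end{thm}
\pf Let $\phi:\Gamma\to\M_R$ be a homomorphism whose image is not virtually
abelian, where $\xi(R)\leq3g-3$. Choose a subgroup $\Gamma_0$ of finite index in
$\Gamma$ satisfying (\ref{standing}), and a maximal $\phi(\Gamma_0)$-invariant
multicurve $C$. By Theorem \ref{sub}, the group $\phi(\Gamma_0)|X$ is
nonelementary for some component $X$ of $R-C$. Shrinking $\Gamma_0$, we may
assume that the resulting homomorphism $\Gamma_0\to\M_X$ also satisfies
(\ref{standing}). By Theorem \ref{killed}, some nonseparating curve survives
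under it. Lemma \ref{single} gives $\xi(X)=3g-3$. Hence $C$ is empty and
$\xi(R)=3g-3$. This proves (a).

Suppose now that $R=S$. By Lemmas \ref{label} and \ref{single}, the map
$a\mapsto\tilde a$ satisfies the hypothesis of Theorem \ref{irmak}. So there is
$f\in\M_S^*$ with $\tilde a=f(a)$ for every nonseparating curve $a$. Let $N$ be
the index of $\Gamma_0$ in $\M_S$. For $\gamma\in\Gamma$ we have
\[
\phi(\gamma)\,\phi(t_a^N)\,\phi(\gamma)^{-1}=\phi(t_{\gamma(a)}^N),
\]
and therefore $\phi(\gamma)f(a)=f\gamma(a)$. Thus
$\gamma^{-1}f^{-1}\phi(\gamma)f$ is an orientation preserving class which fixes
every nonseparating curve. It is central in $\M_S$, and hence trivial. So
$\phi(\gamma)=f\gamma f^{-1}$. \epf

\begin{cor}
Let $S$ and $\Gamma$ be as in Theorem \ref{main}.

{\rm (a)} Every endomorphism of $\Gamma$ is an automorphism or has virtually
abelian image.

{\rm (b)} The group $\Gamma$ does not map onto a finite index subgroup of the
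mapping class group of a closed surface of genus $h$ with $1\leq h<g$, nor onto
a nonabelian free group.
\end{cor}
\pf A conjugate of $\Gamma$ by an element of $\M_S^*$ has the same index as
$\Gamma$, so it equals $\Gamma$ if it is contained in it. This gives (a). Part
(b) follows from Theorem \ref{main}(a), since the mapping class group of the
torus is that of the once punctured torus and contains all finitely generated
free groups. \epf

\noindent{\bf Remark}: Some restriction on the genus is needed. In genus two the
mapping class group has finite index subgroups mapping onto nonabelian free
groups, and Theorems \ref{killed} and \ref{main} are then false. The constant
$g_0$ can be computed from the proof of Lemma \ref{decay}, but it is large, and
we have not tried to find the best value. When $\xi(R)>3g-3$, covering spaces
give further homomorphisms. In that range we prove only Theorem \ref{killed},
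and not a classification.

\end{document}
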